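\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\mn}{\medskip\noindent}

\begin{document}

\begin{center}
{\Large\bf Sharp Thresholds for the Running Time of DPLL\\[2mm] on Random Formulas}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\mn {\bf Abstract.} On a random $k$-CNF formula with $n$ variables and $rn$ clauses, the simplest DPLL algorithms succeed without backtracking, with probability bounded away from $0$, when $r$ is below an explicit constant $r_k$. It has long been predicted that they need exponential time as soon as $r>r_k$. We prove this for every $k\ge3$, and show that below $r_k$ the search tree has linear size with high probability. For $k=3$ the threshold is $8/3$. For the generalized unit clause heuristic, exponential time begins at the Frieze--Suen constant $3.003\ldots$. The lower bounds remain true if every dead end is refuted by a shortest resolution proof.

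The proof uses Kim's cut-off line algorithm, with the roles of clauses and variables exchanged. The algorithm gives failure bounds strong enough to withstand a small linear number of hints, and we show that a subexponential search can be replaced by such hints.

\section{Introduction}

Most complete satisfiability solvers descend from the backtracking procedure known as DPLL \cite{DLL}. Given a formula, the procedure first applies {\em unit propagation}: while there is a clause of length one, it sets that literal true, and deletes satisfied clauses and false literals. The call fails if an empty clause appears. Otherwise it succeeds if no variable is left. In the remaining case a {\em heuristic} proposes a literal $y$. The procedure calls itself with $y$ true and, should that call fail, with $y$ false. We measure running time by the number of calls.

Three heuristics have been studied most. ORDERED proposes $\bar x_i$ for the first unassigned variable $x_i$. The unit clause heuristic UC proposes a uniformly random unassigned literal. The generalized unit clause heuristic GUC proposes a random literal of a random shortest clause.

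Let $F_k(n,r)$ consist of $\lfloor rn\rfloor$ independent uniform clauses, each on $k$ distinct variables out of $n$. Put
$$ r_k=\frac{2^{k-1}}{k}\Big(\frac{k-1}{k-2}\Big)^{k-2}, $$
so that $r_3=8/3$. Let $r_{\rm G}=3.003\ldots$ be the larger root of $3r-2\log(3r/2)=6$. Chao and Franco \cite{CF1,CF2} proved that for $r<r_k$, with probability bounded away from $0$, UC satisfies $F_k(n,r)$ without backtracking. Frieze and Suen \cite{FS} proved the same for GUC when $k=3$ and $r<r_{\rm G}$. Both constants lie well inside the satisfiable range.

Does backtracking carry these heuristics any further in polynomial time? Cocco and Monasson \cite{CM} predicted in 2001, by methods of statistical physics, that the running time becomes exponential exactly where the search without backtracking stops working. The first rigorous bounds are due to Achlioptas, Beame and Molloy \cite{ABM1,ABM2}. They obtained exponential time for ORDERED, with probability bounded away from $0$, for $r\ge3.81$ when $k=3$, and at a constant factor above $r_k$ when $k\ge4$. For $k=3$, Achlioptas and Menchaca-Mendez \cite{AM2} reached $r>2.78$ for ORDERED and $r>3.1$ for GUC.

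We close these gaps. Throughout, whp means with probability tending to $1$ as $n\to\infty$. Say that a heuristic is {\em trapped} on a random formula if there is $c>0$ such that, whp, some call of DPLL receives an unsatisfiable formula with no resolution refutation of size at most $2^{cn}$. A failed call that generates $s$ calls yields a refutation of size $O(ns)$. Hence a trapped heuristic makes $2^{\Omega(n)}$ calls whp.

\begin{thm}\label{uc} Let $k\ge3$, and run DPLL with ORDERED or UC on $F_k(n,r)$.

\mn Subcritical Phase: If $r<r_k$, then whp it finds a satisfying assignment in at most $2n+1$ calls.

\mn Supercritical Phase: If $r>r_k$, then it is trapped, and so makes $2^{\Omega(n)}$ calls whp.
\end{thm}

\mn {\bf Myopic heuristics.} A heuristic is {\em myopic} if it sees only the occurrences of the variables already assigned and of the variable it is about to assign. This is the card game model of \cite{A,AS}, with one variable set at a time. A myopic heuristic is {\em blind} if it commits itself to a value before seeing the occurrences of the new variable. All three heuristics above are blind. Precise definitions are in the next section.

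\begin{thm}\label{guc} If $r>r_{\rm G}$, then every blind heuristic, and in particular GUC, is trapped on $F_3(n,r)$.
\end{thm}

By the result of Frieze and Suen, the constant $r_{\rm G}$ is best possible.

\mn {\bf Mixed formulas.} The earlier lower bounds pass through the formula $F_{2,3}(n;1-\eps,\Delta)$, which has $\lfloor(1-\eps)n\rfloor$ random $2$-clauses and $\lfloor\Delta n\rfloor$ random $3$-clauses. One shows that the first branch of the search reaches such a formula, and that this formula is unsatisfiable. It is satisfiable whp if $\Delta\le2/3$ \cite{AKKK}, and unsatisfiable whp if $\Delta\geq 1.001$ and $\eps$ is small \cite{AM1}. It was observed in \cite{ABM1} that sharp thresholds for the running time would follow from the conjecture that $1.001$ can be replaced by every $\Delta>2/3$. Replica calculations disagree about this conjecture \cite{MZ,BMW}. We prove its algorithmic consequence without deciding whether the formula is satisfiable.

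\begin{thm}\label{mixed} Consider $F_{2,3}(n;1-\eps,\Delta)$ with $0<\eps<1$ fixed.

\mn Subcritical Phase: If $\Delta\le2/3$, then whp DPLL with ORDERED or UC finds a satisfying assignment in at most $2n+1$ calls.

\mn Supercritical Phase: If $\Delta>2/3$ and $\eps$ is small enough in terms of $\Delta$, then every myopic heuristic is trapped.
\end{thm}

Since the lower bounds concern general resolution, they also apply to some solvers that learn clauses.

\begin{cor}\label{learn} Let $r>r_k$. Consider a solver that may learn clauses by resolution, propagate on them, backjump and restart. Suppose that each decision gives the first unassigned variable its preferred value. The order and the preferred values may change at restarts, along a sequence chosen independently of the formula. Then whp the solver performs $2^{\Omega(n)}$ resolution steps or restarts on $F_k(n,r)$.
\end{cor}

\mn {\bf The cut-off line and hints.} Kim \cite{K} analyzed cores of random hypergraphs and the pure literal algorithm by giving every clone of a vertex a uniform random number. A moving cut-off line then assembles the edges while the algorithm runs. What the line does to one vertex is independent of what it does to the others, however the clones are chosen. We use this idea with clauses in the place of vertices, so that the line assembles the variables. It shows that above the thresholds {\em every} heuristic of the relevant class, run without backtracking, succeeds with probability $e^{-\Omega(n)}$.

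The uniformity over the class lets us deal with backtracking. Suppose that all dead ends of a successful search have short refutations. We show that the solution found then contains a small set of literals, the hints, from which unit propagation anticipates every dead end. A heuristic equipped with a fixed set of hints is another heuristic of the same class, and there are too few sets of hints to overcome the factor $e^{-\Omega(n)}$.

The resolution bound uses the width method of Ben-Sasson and Wigderson \cite{BW}. Counting pure literals, with long chains of $2$-clauses as the obstacle, comes from \cite{ABM1}. Enlarging a partial assignment until the remaining formula expands is in the spirit of the closure used by Alekhnovich, Hirsch and Itsykson \cite{AHI} for linear systems. Sets of hints resemble the backdoors of \cite{WGS}.

\medskip
Section \ref{model} defines the model and the heuristics. Section \ref{line} presents the cut-off line algorithm, and Section \ref{main} the main lemma. Hints are constructed in Section \ref{hints}. The supercritical and subcritical phases are treated in Sections \ref{super} and \ref{sub}, and Section \ref{remarks} contains closing remarks.

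\section{The Cloning Model and Myopic Heuristics}\label{model}

Fix $k$ and $K$. Take at most $Kn$ clauses with prescribed lengths between $2$ and $k$, where a clause of length $j$ consists of $j$ {\em clones}. A {\em cloning formula} is obtained by giving every clone an independent uniform {\em label} among the $2n$ literals. For a single clause length, this is the Poisson cloning model of \cite{K} conditioned on its number of clones.

The formula is {\em simple} if no clause contains a variable twice. This has probability at least $(1-k^2/n)^{Kn}$, which is bounded away from $0$. Conditioned on being simple, the formula has the distribution used in the introduction. So we may prove all whp statements in the cloning model.

For a consistent set $A$ of literals, $F|A$ is the formula left when these literals are set true. The {\em incidence graph} of a formula is the bipartite multigraph on clauses and variables with one edge for each clone. The {\em excess} of a graph is its number of edges minus its number of vertices.

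\begin{lem}\label{sparse} For every positive integer $L$ there is $\gamma>0$ such that whp

\noindent (i) every set $S$ of at most $\gamma n$ clauses, together with its variables, spans a graph of excess at most $|S|/(24L)$;

\noindent (ii) at most $n/L$ variables lie on cycles that contain at most $20L$ clauses.
\end{lem}

\begin{proof} Let $\eta=1/(24L)$. Expose the clones of $s$ given clauses one by one, and call a clone a repeat if its variable has already appeared. The excess is the number of repeats minus $s$. Thus (i) fails with probability at most
$$\sum_{1\le s\le\gamma n}\Big(\frac{eKn}{s}\Big)^s2^{ks}\Big(\frac{ks}{n}\Big)^{(1+\eta)s}
\le\sum_{1\le s\le\gamma n}\big(eK2^kk^2(s/n)^\eta\big)^s ,$$
which is $o(1)$ for small $\gamma$. The expected number of cycles with $j$ clauses is at most $(Kk^2)^j$, which gives (ii).
\end{proof}

A simple formula satisfying (i) and (ii) is called {\em $L$-sparse}.

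At a node of the search, a clone is {\em hidden} if its variable is unassigned. A clause is {\em live} if none of its clones is true. Its {\em length} is then the number of its hidden clones. A heuristic is {\em myopic} if it acts as follows.

\mn (a) It {\em nominates} an unassigned literal $y$, either by naming it or by pointing at a hidden clone, whose label is then $y$. The choice may depend on the sequence of decisions leading to the node, on the labels of all clones that are not hidden, and on random bits independent of the formula.

\mn (b) It is shown which clones are labelled $y$ and which $\bar y$. It then proposes $y$ or $\bar y$.

\medskip
The heuristic is {\em blind} if it always proposes the nominated literal. It is {\em plain} if, in addition, it always nominates by name. ORDERED and UC are plain, and GUC is blind. We regard a heuristic as defined for all labellings, extending it arbitrarily within its class if necessary.

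A {\em descent} is a run of $n$ steps without backtracking, each step assigning one variable. If there is a live clause of length one, the step is {\em forced}: it points at the hidden clone of the first such clause and sets its label true. Otherwise the step is {\em free}, and sets true the literal proposed by a myopic heuristic. Empty clauses are ignored until the end, and the descent {\em succeeds} if there is none. A descent is blind or plain if its heuristic is.

\section{The Clause Cell and the Cut-Off Line Algorithm}\label{line}

Give every clone a uniform number in $[0,1)$ and a uniform sign, all independently. Draw a horizontal segment for each clause and mark on it the numbers of its clones. We call this picture the {\em clause cell}. After $t$ steps, the cut-off line is the vertical line at $\theta_t=1-t/n$.

\mn {\bf The cut-off line algorithm.} Initially no clone is labelled. In step $t$ the descent nominates a literal $y$. If it does so by pointing at a clone, then $y$ is drawn uniformly from the unassigned literals and becomes the label of that clone. Next, move the line from $\theta_{t-1}$ to $\theta_t$. Each unlabelled clone that the line passes gets the label $y$ if its sign is $+$, and $\bar y$ if its sign is $-$. Finally, the descent sets $y$ or $\bar y$ true.

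\begin{lem}\label{cell} The algorithm generates the cloning formula together with the run of the descent. Given the first $t$ steps, the hidden clones have independent uniform numbers in $[0,\theta_t)$ and independent uniform signs. Their eventual labels are independent and uniform among the unassigned literals.

If the descent is plain and $j\ge2$, then a clause is live of length $j$ after step $t$ if and only if exactly $j$ of its numbers are below $\theta_t$ and all its other clones have sign $-$.
\end{lem}

\begin{proof} All that the first $t$ steps reveal about a hidden clone is that its number is below $\theta_t$. In the cloning model, all that they reveal is that its variable is unassigned. In both models, therefore, each hidden clone other than the one pointed at receives in step $t+1$ each of the labels $y,\bar y$ with probability $1/(2(n-t))$, independently of the others. The first part follows by induction.

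A plain descent points only at the last hidden clone of a clause, and such a clause has at most one number below the line. Every other clone is labelled when the line passes it, and is true exactly when its sign is $+$. This gives the second part.
\end{proof}

For general descents we follow each clause through the chance that it will be short at a later time. Fix $u>0$ and times $t_0<\tau\le(1-u)n$, and condition on the first $t_0$ steps. {\em Mark} some live clauses of length at most $3$, and let $J$ be $\{1\}$ or $\{1,2\}$. For $t_0\le t\le\tau$, put $\rho_t=\theta_\tau/\theta_t$. A marked clause that is live of length $j$ after step $t$ has {\em weight}
$$ w_j=\sum_{i\in J,\ i\le j}\binom ji\rho_t^{\,i}\Big(\frac{1-\rho_t}{2}\Big)^{j-i}. $$
All other clauses have weight $0$. Thus $w_j$ is the probability that the number of its hidden clones below $\theta_\tau$ belongs to $J$ and its other hidden clones have sign $-$. With $\rho=\rho_t$,
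\begin{align}
J=\{1\}:&\qquad w_1=\rho,\quad w_2=\rho(1-\rho),\quad w_3=\tfrac34\rho(1-\rho)^2; \label{w1}\\
J=\{1,2\}:&\qquad w_1=w_2=\rho,\quad w_3=\tfrac34\rho(1-\rho^2). \label{w2}
\end{align}
Let $W_t$ be the total weight after step $t$. Then $W_\tau$ is the number of marked live clauses whose length after step $\tau$ is in $J$. Write $E_t$ for expectation given the first $t$ steps.

\begin{lem}[Cut-off Line Lemma]\label{cut} The inequality
\begin{equation}\label{drift} E_{t-1}[W_t-W_{t-1}]\ge-\rho_{t-1} \end{equation}
holds at every forced step, and at every step of a blind descent. If it holds for all $t_0<t\le\tau$, then for every fixed $\eta>0$,
$$\Pr\big[\,W_\tau\le W_{t_0}+(n-\tau)\log\rho_{t_0}-\eta n\,\big]\le e^{-\Omega(n)},$$
where the implied constant depends only on $K$, $u$ and $\eta$.
\end{lem}

\begin{proof} Suppose that the nominated literal is set true in step $t$. For a marked clause that is not pointed at, the weights before and after the step are conditional probabilities of one and the same event in the cell. So its expected weight does not change. The clause pointed at, if any, loses at most its weight, which is at most $\rho_{t-1}$ by (\ref{w1}) and (\ref{w2}). This proves (\ref{drift}).

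Let $Y_t=W_t-W_{t-1}+\rho_{t-1}$. A clause with no clone labelled in step $t$ changes its weight by $O(1/n)$, and any other clause by at most $1$. The number of marked clones labelled by the line in this step is binomial with mean at most $3K/u$. Hence $E_{t-1}e^{|Y_t|}=O(1)$. As $E_{t-1}Y_t\ge0$, Taylor's formula gives $E_{t-1}e^{-\xi Y_t}\le e^{C\xi^2}$ for $0<\xi\le1/2$ and a constant $C$. So
$$\Pr\Big[\sum_{t=t_0+1}^{\tau}Y_t\le-\eta n\Big]\le e^{(C\xi^2-\xi\eta)n},$$
which is $e^{-\Omega(n)}$ for small $\xi$. Finally,
$$\sum_{t=t_0+1}^\tau\rho_{t-1}=(n-\tau)\sum_{i=n-\tau+1}^{n-t_0}\frac1i\le-(n-\tau)\log\rho_{t_0}. \qedhere$$
\end{proof}

\section{Descents and Main Lemma}\label{main}

The implied constants in this section do not depend on the descent.

\begin{lem}[Main Lemma]\label{mainl} Fix $u>0$, $0\le a\le1.1$, $0\le b\le0.7$ and $0<\delta\le0.01$ such that
\begin{equation}\label{cond} a\delta+\tfrac34b\delta^2+\log(1-\delta)>0. \end{equation}
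Suppose that after step $t_0$ of a descent there are $N\ge un$ unassigned variables, at least $aN$ live clauses of length $1$ or $2$, and at least $bN$ live clauses of length $3$. Then the conditional probability that the descent succeeds is $e^{-\Omega(n)}$.
\end{lem}

\begin{proof} Mark $\lfloor aN\rfloor$ clauses of the first kind and $\lfloor bN\rfloor$ of the second. Take $J=\{1\}$ and $\tau=t_0+\lfloor\delta N\rfloor$. Then $\rho_t\ge0.99$ and $n-t\ge0.99N$ for $t_0\le t\le\tau$.

We check (\ref{drift}) at a free step. No live clause has length one, so the clause pointed at, if any, has weight at most $0.01$. Let $W^+$ be the total weight that the other clauses would have if the nominated literal were set true. Let $W^-$ be the same quantity if it were set false. Reversing the signs of the clones passed by the line exchanges $W^+$ and $W^-$. So both have mean equal to the weight of these clauses before the step. Whatever the heuristic proposes,
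$$W_t\ge\min\{W^+,W^-\}=\tfrac12(W^++W^-)-\tfrac12|W^+-W^-|.$$

The difference $W^+-W^-$ is a sum of at most $1.8N$ independent symmetric terms, one for each marked clause, and each term is at most $1$ in absolute value. The term of a clause of length $2$ is nonzero with probability at most $2/(0.99N)$. The term of a clause of length $3$ is nonzero with probability at most $3/(0.99N)$, and exceeds $0.01$ in absolute value with probability $O(N^{-2})$. For large $n$, every term therefore has variance at most $2/(0.99N)$. By the Cauchy--Schwarz inequality,
$$E_{t-1}[W_t-W_{t-1}]\ge-0.01-\tfrac12\sqrt{3.6/0.99}>-0.97>-\rho_{t-1}.$$

So Lemma \ref{cut} applies. By (\ref{w1}),
$$W_{t_0}+(n-\tau)\log\rho_{t_0}\ge(1-\delta)N\Big(a\delta+\tfrac34b\delta^2+\log(1-\delta)\Big)-O(1).$$
Hence there is $\eta>0$ such that, with probability $1-e^{-\Omega(n)}$, at least $2g$ live clauses have length one after step $\tau$, where $g=\lceil\eta n\rceil$.

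The labels of their hidden clones are independent and uniform among $2(n-\tau)$ literals, and the descent can succeed only if no two of them are complementary. The first $g$ labels take fewer than $\beta n$ distinct values with probability at most $4^n(\beta n/(n-\tau))^g$. This is at most $e^{-n}$ for a small constant $\beta>0$. If they take at least $\beta n$ values, then the next $g$ labels avoid all their negations with probability at most $(1-\beta/2)^g$.
\end{proof}

\begin{cor}\label{fail} Each of the following descents succeeds with probability $e^{-\Omega(n)}$ in the cloning model:

\noindent (i) a plain descent on $F_k(n,r)$, if $r>r_k$;

\noindent (ii) a blind descent on $F_3(n,r)$, if $r>r_{\rm G}$;

\noindent (iii) any descent on $F_{2,3}(n;1-\eps,\Delta)$, if $\Delta>2/3$ and $\eps$ is small enough in terms of $\Delta$.
\end{cor}

\begin{proof} If $a>1$ and $b=0$, then (\ref{cond}) holds for small $\delta$. In (i) and (ii) it is therefore enough to find a time $t$ with $n-t=\Omega(n)$ and a constant $a>1$ such that, with probability $1-e^{-\Omega(n)}$, at least $a(n-t)$ live clauses have length $1$ or $2$ after step $t$.

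(i) By Lemma \ref{cell}, the number of live clauses of length $2$ after step $t=xn$ is binomial with mean
$$ (n-t)\,r\binom k2(1-x)(x/2)^{k-2}+O(1). $$
For $t=\lfloor n(k-2)/(k-1)\rfloor$ this is $(n-t)r/r_k+O(1)$, and the Chernoff bound applies.

(ii) Let $u=\sqrt{2/(3r)}$. Apply Lemma \ref{cut} with $t_0=0$, $\tau=\lfloor(1-u)n\rfloor$, $J=\{1,2\}$ and all clauses marked. By (\ref{w2}),
$$\frac{W_0+(n-\tau)\log\rho_0}{n-\tau}\ \longrightarrow\ \frac{3r}{4}(1-u^2)+\log u=\frac{3r-2-2\log(3r/2)}{4}.$$
The limit exceeds $1$ when $r>r_{\rm G}$.

(iii) Apply Lemma \ref{mainl} with $t_0=0$, $a=1-2\eps$ and $2/3<b<\min\{\Delta,0.7\}$. The left side of (\ref{cond}) equals $-2\eps\delta+(\frac34b-\frac12)\delta^2-O(\delta^3)$. It is positive if first $\delta$ and then $\eps$ is chosen small.
\end{proof}

\section{Wrong Turns and Hints}\label{hints}

This section is deterministic, and the heuristic may be arbitrary. We use two facts about resolution. First, restricting a formula by a partial assignment does not increase the size of its shortest refutation. Second, suppose that a formula on at most $n$ variables has clauses of length at most $k$, and that each of its refutations contains a clause of length at least $w\geq k$. Then each of its refutations has size $\exp(\Omega((w-k)^2/n))$ \cite{BW}.

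Fix $L$. A {\em chain} in a formula is a sequence of literals $y_0,\ldots,y_{2L}$ on distinct variables such that $\bar y_{i-1}\vee y_i$ is a clause for $1\le i\le 2L$. A consistent set $B$ of literals is {\em tame} if $F|B$ has no clause of length less than $2$, no chain, and no cycle with at most $20L$ clauses.

\begin{lem}\label{hard} There is $c_L>0$ with the following property for large $n$. If $F$ is $L$-sparse, $B$ is tame, and the variable of the literal $y$ is not assigned by $B$, then $F|(B\cup\{y\})$ has no refutation of size at most $2^{c_Ln}$.
\end{lem}

\begin{proof} Let $S$ be a set of at most $\gamma n$ clauses of $F|B$. Let $p$ be the number of its {\em pure} variables, those that occur in $S$ with only one sign. We first show that
\begin{equation}\label{pure} p\ge|S|/(20L). \end{equation}
Deleting a variable of positive degree does not increase the excess. So the incidence graph of $S$ has excess at most $|S|/(24L)$. Twice the excess is $\sum_v(\deg v-2)$, and every vertex of degree one is a pure variable. Hence
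$$\sum_{v:\,\deg v\ge3}(\deg v-2)\le\frac{|S|}{12L}+p.$$
Call a vertex {\em ordinary} if it is a clause of length $2$, or a variable that occurs exactly twice and with opposite signs. Any other vertex has degree at least $3$ or is a pure variable. The sum $D$ of the degrees of these other vertices therefore satisfies
$$D\le3\Big(\frac{|S|}{12L}+p\Big)+2p=\frac{|S|}{4L}+5p.$$

A path of ordinary vertices with $2L+2$ clauses would contain a chain. A cycle of ordinary vertices would either contain such a path or be too short for $B$ to be tame. So the ordinary vertices induce disjoint paths with at most $3L$ clauses each. Each path sends two edges to the other vertices, so there are at most $D/2$ paths. At most $D/3$ clauses are not ordinary. Thus
$$|S|\le 3LD/2+D/3\le2LD\le|S|/2+10Lp,$$
which is (\ref{pure}).

Now take a refutation of $F|(B\cup\{y\})$. For a clause $C$ in it, let $\mu(C)$ be the least size of a set $S$ of clauses of $F|B$ that, together with $y$, implies $C$. For such a smallest $S$, every pure variable $x$ other than that of $y$ occurs in $C$. Indeed, let $C'\in S$ contain $x$. By minimality, some assignment satisfies $y$ and $S\setminus\{C'\}$ and falsifies both $C$ and $C'$. Changing the value of $x$ satisfies $y$ and all of $S$, and hence $C$.

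Suppose that the empty clause had $\mu\le\gamma n$. Its set $S$ would have $p\le1$, so $|S|\le20L$ by (\ref{pure}), and the incidence graph of $S$ would be a forest. Root each tree at a variable, using the variable of $y$ if it occurs. Every clause has a child and can be satisfied by that child. So $S$ would be consistent with $y$, a contradiction.

Initial clauses have $\mu\le1$, and $\mu$ is subadditive under resolution. Hence some clause has $\gamma n/2<\mu\le\gamma n$. By (\ref{pure}), its length is at least $\gamma n/(40L)-1$. The size bound follows.
\end{proof}

Suppose that $F$ is satisfiable, and let $\sigma$ be the set of true literals in the solution found by DPLL. Let $y_1,y_2,\ldots$ be the literals proposed on the path from the root to $\sigma$, and let $a_i$ be whichever of $y_i,\bar y_i$ lies in $\sigma$. For $A\subseteq\sigma$, let $\cl(A)$ be its closure under unit propagation. This operator is monotone, and $\cl(A)\subseteq\sigma$. Put $A_i=\cl(\{a_1,\ldots,a_i\})$.

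We call $i$ a {\em wrong turn} if $a_i=\bar y_i$. In that case a call of DPLL received the unsatisfiable formula $F|(A_{i-1}\cup\{y_i\})$. The wrong turn is {\em cheap} if this formula has a refutation of size at most $2^{c_Ln}$.

\begin{lem}[Hint Lemma]\label{hint} Suppose that $F$ is $L$-sparse and satisfiable, and that all wrong turns are cheap. Then there is $I\subseteq\sigma$ with $|I|\le2n/L$ such that
$$a_i\in\cl(I\cup\{a_1,\ldots,a_{i-1}\})\quad\mbox{for every wrong turn $i$.}$$
\end{lem}

\begin{proof} Start with $I$ equal to the set of literals of $\sigma$ whose variables lie on cycles with at most $20L$ clauses. There are at most $n/L$ of them.

Any closed set $B$ with $I\subseteq B\subseteq\sigma$ can be made tame as follows. While $F|B$ has a chain $z_0,\ldots,z_{2L}$, add whichever of $z_L,\bar z_L$ lies in $\sigma$ to both $I$ and $B$, and replace $B$ by its closure. If $z_L\in\sigma$, this adds $z_L,\ldots,z_{2L}$ to $B$. Otherwise it adds $\bar z_0,\ldots,\bar z_L$. In either case one hint assigns more than $L$ new variables.

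Let $B_0$ be obtained in this way from $\cl(I)$, and then let $B_i$ be obtained from $\cl(B_{i-1}\cup\{a_i\})$. The sets $B_i$ increase, so at most $n/L$ hints are added in all. For the final set $I$,
$$A_i\subseteq B_i\subseteq\cl(I\cup\{a_1,\ldots,a_i\}).$$
Let $i$ be a wrong turn, and suppose that $a_i\notin B_{i-1}$. Then $B_{i-1}$ does not assign the variable of $y_i$, and $F|(B_{i-1}\cup\{y_i\})$ is a restriction of $F|(A_{i-1}\cup\{y_i\})$. So it has a refutation of size at most $2^{c_Ln}$, contrary to Lemma \ref{hard}.
\end{proof}

\section{The Supercritical Phase}\label{super}

We prove Theorem \ref{guc} and the supercritical parts of Theorems \ref{uc} and \ref{mixed} together. Let the formula and the class of the heuristic $\mathcal H$ be as in one of the three cases of Corollary \ref{fail}. Choose $c>0$ such that, for large $n$, every descent of that class succeeds with probability at most $e^{-2cn}$. Then choose $L$ so large that there are at most $e^{cn}$ sets of at most $2n/L$ literals. Fix in advance the random bits that $\mathcal H$ would use at each possible node.

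For each such set $I$ we define a descent $\mathcal D_I$. Besides its own set $B$ of true literals, it maintains a simulated path of decisions of $\mathcal H$, all of which lie in $B$.

\mn {\bf The descent $\mathcal D_I$.} At a free step, do the following.

\mn (a) If an empty clause has appeared, name the first unassigned literal and set it true. Otherwise, if some literal of $I$ has an unassigned variable, name the first such literal and set it true. If neither case applies, go to (b).

\mn (b) Let $\mathcal H$ nominate at the end of the simulated path. If the nominated variable is assigned by $B$, append its literal in $B$ to the path, and repeat (b). Otherwise make the same nomination, set true the literal that $\mathcal H$ proposes, and append it to the path.

\medskip
In (b), the set $B$ is closed under unit propagation and falsifies no clause. So propagation from the simulated decisions stays inside $B$, and everything that $\mathcal H$ may see is visible to $\mathcal D_I$. If $\mathcal H$ points at a clone, then its variable is assigned by $B$ exactly when the clone is not hidden from $\mathcal D_I$. Therefore $\mathcal D_I$ is a descent, and it is blind or plain if $\mathcal H$ is.

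Suppose that $F$ satisfies the hypotheses of Lemma \ref{hint}, and let $I$ be the set given there. We claim that $\mathcal D_I$ outputs $\sigma$. Assume inductively that the simulated path is $a_1,\ldots,a_{i-1}$ and that $B=\cl(I\cup\{a_1,\ldots,a_{i-1}\})$. Then $\mathcal H$ nominates the variable of $y_i$. If $B$ assigns this variable, then $a_i$ is appended, since $B\subseteq\sigma$. If not, then $i$ is not a wrong turn, by the choice of $I$. So $y_i=a_i$ is set true and appended. This proves the claim.

A union bound over $I$ now gives
\begin{equation}\label{key}
\Pr[\,F\mbox{ is $L$-sparse and satisfiable, and all wrong turns are cheap}\,]\le e^{cn}e^{-2cn}=e^{-cn}.
\end{equation}
By Lemma \ref{sparse}, whp a simple $F$ is either unsatisfiable or has a wrong turn that is not cheap.

The unsatisfiable case is covered by known results. For fixed $k\ge3$ and $r$, there is $c'>0$ such that whp $F_k(n,r)$ has no resolution refutation of size at most $2^{c'n}$ \cite{CS}. The same holds for $F_{2,3}(n;1-\eps,\Delta)$ with fixed $\eps,\Delta>0$ \cite{ABM1}. (The statements for large densities imply those for small ones, by passing to a subformula.) If $F$ is unsatisfiable, the first call is therefore the required one. Hence $\mathcal H$ is trapped. \qed

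\mn {\bf Proof of Corollary \ref{learn}.} An order with preferred values defines a plain heuristic. By (\ref{key}), whp $F$ is unsatisfiable or each of the first $e^{cn/2}$ orders in the sequence has a wrong turn that is not cheap. If $F$ is unsatisfiable, the solver must refute it, and \cite{CS} applies.

Otherwise, suppose that the solver finds a solution $\sigma$ while using one of these orders, after $s$ resolution steps. Rename the literals so that the order is $x_1,\ldots,x_n$ and false is preferred. If $x_i\in\sigma$, then $x_i$ was propagated. The decisions preceding it in the final sequence of assignments were made while $x_i$ was unassigned, so they concern variables of smaller index. Resolving along the propagation, we obtain a refutation of size $O(s+n)$ for $F$ restricted by $\bar x_i$ and by the values of $x_1,\ldots,x_{i-1}$ in $\sigma$.

It follows that $\sigma$ is the lexicographically first solution, which is the one DPLL finds with this order. It also follows that every wrong turn has a refutation of size $O(s+n)$. Hence $s=2^{\Omega(n)}$. \qed

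\section{The Subcritical Phase}\label{sub}

Suppose that the formula has $\lfloor\alpha_jn\rfloor$ clauses of length $j$ for $2\le j\le k$, and put
$$\lambda(x)=\sum_{j=2}^k\alpha_j\binom j2(1-x)(x/2)^{j-2}.$$
For $F_k(n,r)$, the maximum of $\lambda$ on $[0,1]$ is $r/r_k$. For $F_{2,3}(n;1-\eps,\Delta)$ with $\Delta\le2/3$, we have $\lambda(x)\le1-x^2-\eps(1-x)<1$. So the remaining parts of Theorems \ref{uc} and \ref{mixed} follow from the next theorem.

\begin{thm}\label{subthm} If $\max_{[0,1]}\lambda<1$, then whp DPLL with ORDERED or UC finds a satisfying assignment, and every wrong turn is refuted by unit propagation alone. In particular, there are at most $2n+1$ calls.
\end{thm}

A literal {\em fails} if setting it true and propagating produces an empty clause. A variable is {\em bad} if at least one of its literals fails, and {\em fatal} if both do.

We will use the following observation twice. If all clauses of a formula have length at least $2$ and every component of its incidence graph has at most one cycle, then the formula is satisfiable. Indeed, $s$ clauses containing $v$ variables span at least $2s$ and at most $s+v$ edges. So $v\geq s$, and Hall's theorem gives each clause a variable of its own.

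\begin{lem}\label{bad} Consider a cloning formula on $N$ variables with at most $K'N$ clauses, of lengths between $2$ and $k$. Suppose that at most $(1-\kappa)N$ clauses have length $2$, where $\kappa>0$. Let $X$ be the number of bad variables.

\noindent (i) There is $C=C(k,K',\kappa)$ such that $E[X^q]\le(Cq)^q$ for every fixed integer $q\ge1$ and all large $N$.

\noindent (ii) A given variable is fatal with probability $o(1/N)$.
\end{lem}

\begin{proof} To {\em explore} a variable $x$, put $x$ and $\bar x$ in a queue, and scan the queued literals in turn. To scan $y$, test the unexposed clones one by one for the label $\bar y$. When such a clone is found, call it a {\em parent}, and expose the other clones of its clause. A {\em collision} occurs whenever one of these other clones has a variable that has been seen before. If the clause has length $2$ and there is no collision, its other literal joins the queue.

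If there is no collision, then $x$ is not bad. For in that case the only clones labelled with negations of scanned literals are parents. By induction, propagation from $x$ or $\bar x$ sets only scanned literals true, and falsifies at most one clone of any clause.

While at most $\sqrt N$ variables have been seen, the unexposed clones have independent labels, each uniform on a set of at least $2N-2\sqrt N$ literals. The number of literals queued in a scan is then dominated by a binomial variable of mean at most $1-\kappa/2$. The number of clauses exposed in a scan is dominated by a binomial variable of bounded mean. Let $M$ be the number of non-parent clones exposed in one exploration. Comparison with a subcritical branching process gives constants $\beta,C_1>0$ with
\begin{equation}\label{tail} \Pr[M\ge j]\le C_1e^{-2\beta j}\qquad(j\le N^{1/3}). \end{equation}

(i) Choose $x_1,\ldots,x_q$ independently and uniformly, exploring each before the next is chosen. Call the $i$th exploration {\em spoilt} if $x_i$ has been seen before, or a collision occurs, or $M$ reaches $\lfloor N^{1/3}\rfloor$. Variables seen in earlier explorations count towards collisions. A spoilt exploration is stopped once the current clause has been exposed. An unspoilt exploration meets no clause exposed earlier, so its variable is not bad.

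Let $D_i$ be the number of new variables seen in the $i$th exploration, and let $s_i=1+D_1+\cdots+D_i$. Given that a $j$th non-parent clone is about to be exposed, it causes a collision with probability at most $2(s_{i-1}+j)/N$. Hence, conditioned on the earlier explorations, (\ref{tail}) gives
$$E[e^{\beta D_i};\ \mbox{spoilt}]\le\frac{s_{i-1}}N+\sum_{j\ge1}e^{\beta(j+k)}C_1e^{-2\beta j}\,\frac{2(s_{i-1}+j)}N+o(1/N)\le\frac{C_2s_{i-1}}N.$$
It follows that
$$E\Big[\prod_{i=1}^q\frac{e^{\beta D_i}}{s_{i-1}};\ \mbox{all spoilt}\Big]\le(C_2/N)^q.$$
The product is at least $e^{\beta(s_q-1)}/s_q^q\ge e^{-\beta}\beta^q/q!$. Therefore
$$E[X^q]\le N^q\Pr[\mbox{all spoilt}]\le e^\beta q!\,(C_2/\beta)^q.$$

(ii) Explore $x$. At the first collision, finish exposing the current clause, queue all unscanned literals of all variables seen so far, and continue. By (\ref{tail}), with probability $1-o(1/N)$ at most $\log^5N$ clones are exposed in all. Two collisions occur among these with probability $O(N^{-2}\log^{20}N)$.

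Suppose that there is exactly one collision. All literals of the clauses exposed up to that moment are scanned. In a later clause, only the parent is the negation of a scanned literal. By induction, propagation from $x$ or $\bar x$ again sets only scanned literals true, and so uses and falsifies only exposed clauses. The exposed clauses span a graph with one cycle, so they can all be satisfied. The literal of $x$ that is true in such an assignment does not fail.
\end{proof}

\mn {\bf Proof of Theorem \ref{subthm}.} The {\em repairing run} picks a uniform unassigned literal $y$. It sets $y$ true if $y$ does not fail, and $\bar y$ true otherwise. It then propagates and repeats, and it stops if it picks a fatal variable. Until a fatal variable is picked, DPLL with UC is the repairing run. The same holds for ORDERED, since by symmetry its order and its preferred values may be taken uniformly at random. So we must show that whp no fatal variable is picked.

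Let $Q$ be the joint law of the formula and the repairing run. Let $P$ be the joint law of the formula and the descent of UC. A {\em state} is a sequence of decisions whose propagation produces no empty clause. For a state, let $Z$ be the number of its decisions whose variables were bad when picked. At such a decision the repairing run is twice as likely as the descent to take the literal that does not fail. At any other decision the two runs behave alike. So, for each formula,
\begin{equation}\label{dens} Q(\mbox{the run visits a given state})=2^{Z}\,P(\mbox{the run visits that state}). \end{equation}

Let $2\kappa=1-\max\lambda$, and let $u=1/(4Kk^2)$, where $K\geq1$. A state is {\em regular} if it leaves $N\ge un$ variables and at most $(1-\kappa)N$ clauses of length $2$. For the moment, stop both runs at the first state that is not regular. Let $Z_i$ be the value of $Z$ at the $i$th state, or at the last state if the run has stopped earlier. Let $X_i$ be the number of bad variables at the $i$th state if it is reached and regular, and let $X_i=0$ otherwise.

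Under $P$, Lemma \ref{cell} shows that the formula left at a state is a cloning formula. So Lemma \ref{bad} gives $E_P[X_i^q]\le(Cq)^q$. For fixed $j\ge0$ and $s=4C(j+1)$, it follows from (\ref{dens}) that
\begin{align*}
E_Q[X_i;\ Z_i=j]&\le s\,Q(Z_i=j)+2^js^{-j}E_P[X_i^{j+1}]\\
&\le4C(j+1)\,Q(Z_i=j)+C(j+1)2^{-j}.
\end{align*}
Fix an integer $\omega\ge1$, and let $z_i=E_Q[\min\{Z_i,\omega\}]$. The next variable picked is bad with probability at most $X_i/(un)$. Summing over $j<\omega$, we get
$$z_{i+1}-z_i\le\frac{4C(z_i+2)}{un}.$$
Hence $z_n\le2e^{4C/u}$, and for large $n$,
\begin{equation}\label{tight} Q(Z_n\ge\omega)\le2e^{4C/u}/\omega. \end{equation}

Now consider the following three events.

\mn (a) A fatal variable is picked at a regular state.

\noindent (b) A state with $N\ge un$ is not regular.

\noindent (c) A state with $N<un$ leaves a formula with two cycles in one component.

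\mn Each has $P$-probability $o(1)$. For (a) this follows from Lemma \ref{bad}(ii). For (b), Lemma \ref{cell} shows that the number of live clauses of length $2$ after step $t$ is a sum of independent indicators with mean $\lambda(t/n)(n-t)+O(1)$, and the Chernoff bound applies.

For (c), let $m_j$ be the number of live clauses of length $j$ after step $t=\lfloor(1-u)n\rfloor$, and let $N=n-t$. By Lemma \ref{cell} and the choice of $u$, whp $\sum_jj(j-1)m_j\le N/2$. Consider the hidden clones of the live clauses of length at least $2$. A component with two cycles contains, for some $i$, a path through $i$ clauses together with two further coincidences among the variables of these clauses. The expected number of such configurations is at most
$$\sum_{i\ge1}(N/2)^iN^{-(i-1)}(ki)^4N^{-2}=O(1/N).$$
The formula left at any later state has an incidence graph contained in this one. So (c) has $P$-probability $o(1)$.

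By (\ref{dens}) and (\ref{tight}), the $Q$-probability that one of the three events occurs is at most $2e^{4C/u}/\omega+2^\omega o(1)$. As $\omega$ is arbitrary, it is $o(1)$. Thus whp the repairing run reaches a state at which every component has at most one cycle. From then on every state leaves a satisfiable formula, so no variable is fatal. \qed

\section{Closing Remarks}\label{remarks}

Our lower bounds place no restriction on how a dead end is refuted. They do require that the proposals on the path to the solution make no use of what was seen inside dead ends. So they do not cover the modified backtracking of \cite{FS}, or solvers that reorder variables according to conflicts. In this respect the bounds of \cite{ABM1,AM2} are more general at the higher densities where they apply, since they allow any behavior after the first contradiction.

For GUC below $r_{\rm G}$ we have relied on \cite{FS}, which gives linear time with probability bounded away from $0$. We expect that it holds whp, but the identity (\ref{dens}) is special to UC. The exponents given by our proofs are very small, and the values predicted in \cite{CM} remain to be established. We have also left open the running time at $r=r_k$. Predictions for a single descent at this density are in \cite{DM}.

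The Hint Lemma holds for every heuristic. It may therefore be useful for rules that inspect the degrees of all literals. For these, the original cell of \cite{K}, with one segment for each literal, seems the natural replacement for the clause cell.

\end{document}
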